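\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Lma}{Lemma}[section]
\newtheorem{Dfi}{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\def\ep{\varepsilon}
\def\al{\alpha}
\def\p{\partial}
\def\bH{\vec{H}}
\def\bB{\vec{B}}
\def\dist{\mathrm{dist}}
\def\dv{\mathrm{div}}
\begin{document}
\title{Willmore energy controls curvature and topology below $8\pi$, uniformly in the codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} We prove that a closed surface in $\R^m$ with Willmore energy $8\pi-\delta$ has its second fundamental form bounded in $L^2$ by a negative power of $\delta$. The constant and the exponent are absolute: they depend neither on $m$ nor on the topology of the surface, which may be non-orientable. The least Willmore energy of a surface therefore approaches $8\pi$ at a polynomial rate in its first Betti number, in all codimensions at once. It follows that Kusner's conjectured bound $6\pi$, and even the bound $2\pi^2$, hold in every $\R^m$ for all topological types outside one finite list. The proof uses no compactness argument and rests on two approximate congruences modulo $4\pi$. We also obtain the bound $6\pi$, in any codimension, for surfaces on which the antipodal map acts preserving the orientation.

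\section{Introduction}

The Willmore energy involves only the trace of the second fundamental form, whereas the analysis of this energy needs the whole tensor to be bounded in $L^2$. One usually passes from the first to the second by prescribing the topology. The purpose of this paper is to show that, below the level $8\pi$, this passage can be made by a direct estimate in which neither the topology nor the ambient dimension appears.

\medskip

Let $\Sigma$ be a closed connected surface, orientable or not, smoothly immersed in $\R^m$. We denote by $\bB$ its second fundamental form, by $\bH=\frac12\,tr\,\bB$ its mean curvature vector, by $\bB^0$ the trace free part of $\bB$ and by $da$ the area element. The {\it Willmore energy} is
\[
W(\Sigma)=\int_\Sigma|\bH|^2\,da\quad.
\]
It is invariant under M\"obius transformations. It is at least $4\pi$, and at least $8\pi$ if $\Sigma$ is not embedded \cite{LY}. Let $b(\Sigma)=\dim H_1(\Sigma,\Z_2)$, which is twice the genus when $\Sigma$ is orientable. Since $|\bB^0|^2=|\bB|^2-2|\bH|^2=2|\bH|^2-2K$, the Gauss--Bonnet theorem gives
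\be
\label{I.1}
\int_\Sigma|\bB^0|^2\,da=2\,(W(\Sigma)-4\pi)+4\pi\,b(\Sigma)\quad.
\ee

Rivi\`ere \cite{Ri1}, extending work of Kuwert and Sch\"atzle \cite{KS} in $\R^3$, proved a weak compactness theorem for Willmore surfaces of $\R^m$ with $W\le 8\pi-\delta$ and bounded topology. The topological hypothesis enters through (\ref{I.1}). Kuwert, Li and Sch\"atzle \cite{KLS} then showed that the infimum $W^m_g$ of the energy among orientable surfaces of genus $g$ in $\R^m$ tends to $8\pi$ as $g\to\infty$, for each fixed $m$. Their proof is by contradiction, through the compactness of integral varifolds in $\R^m$. It gives no rate. It also leaves open the possibility that surfaces of arbitrarily large genus have small energy, provided that $m$ grows with the genus.

Our main result is the following.

\begin{Th}
\label{th-1}{\bf[Curvature and topology below $8\pi$.]}
There exist absolute constants $C$ and $q$ with the following property. For every $m\ge3$ and every closed connected surface $\Sigma$ immersed in $\R^m$ with $W(\Sigma)<8\pi$,
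\be
\label{I.2}
\int_\Sigma|\bB|^2\,da\le\frac{C}{(8\pi-W(\Sigma))^{q}}\quad.
\ee
Consequently every closed connected immersed surface which is not a sphere satisfies
\be
\label{I.3}
W(\Sigma)\ge 8\pi-C\ b(\Sigma)^{-1/q}\quad.
\ee
\hfill$\Box$
\end{Th}

Both the level $8\pi$ and the polynomial form of the estimate are optimal. Indeed Lawson's minimal surfaces $\xi_{g,1}$ have energy less than $8\pi$ \cite{Ku1}, and $8\pi-W(\xi_{g,1})$ is asymptotic to $4\pi\log 2/g$ \cite{HHT}. For large $g$ and all $m\ge 3$ we thus have
\[
\frac{c}{g}\le 8\pi-W^m_g\le\frac{C}{g^{1/q}}\quad.
\]

Lower bounds for $W$ in higher codimension are known only for few topological types. Kusner \cite{Ku2} conjectured that every closed surface other than the sphere has $W\ge6\pi$, the energy of the Veronese projective plane. This holds in $\R^3$ by the theorem of Marques and Neves \cite{MN}, and for projective planes by \cite{LY}. Carlotto, Li and Wang \cite{CLW} proved it in $\R^4$ for surfaces with non zero normal Euler number. Ni and Wang \cite{NW} have recently proved $W\ge2\pi^2$ for tori in every $\R^m$, and have announced the bound $6\pi$ for Klein bottles. We obtain the following.

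\begin{Th}
\label{th-2}{\bf[Lower bounds in all codimensions.]}
There exist absolute constants $b_0$ and $\ep_1>0$ such that, for every $m$ and every closed connected surface $\Sigma$ immersed in $\R^m$,
\begin{itemize}
\item[i)] if $b(\Sigma)\ge b_0$, then $W(\Sigma)>2\pi^2>6\pi$,
\item[ii)] if $\Sigma$ is not a sphere, then $W(\Sigma)\ge4\pi+\ep_1$.\hfill$\Box$
\end{itemize}
\end{Th}

Such bounds govern the degeneration of the conformal structure. For $g\ge2$ set
\[
\omega^m_g=\min\Big\{4\pi+\sum_{i}(W^m_{g_i}-4\pi)\ :\ g=g_1+\dots+g_k,\ 1\le g_i<g\Big\}\quad.
\]
Kuwert and Li \cite{KL} and Rivi\`ere \cite{Ri2} proved that the immersions of genus $g$ into $\R^m$ with $W\le\min\{8\pi,\omega_g^m\}-\delta$ induce conformal structures lying in a compact part of the moduli space. This is the hypothesis required by the energy quantization theorem of \cite{BR}.

\begin{Th}
\label{th-3}{\bf[Conformal classes below $8\pi$.]}
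There exists $g_0$ such that $\omega^m_g\ge8\pi$ for all $g\ge g_0$ and all $m\ge3$. For such $g$, the conformal structures induced by immersions into $\R^m$ with $W\le8\pi-\delta$ therefore lie in a compact part of the moduli space.\hfill$\Box$
\end{Th}

Our last result needs no lower bound on the genus. In $S^3$, antipodally symmetric surfaces were treated, with the sharp constant $2\pi^2$, by Ros \cite{Ros} and Topping \cite{Top}.

\begin{Th}
\label{th-4}{\bf[Antipodal surfaces.]}
Let $\Sigma$ be a closed connected oriented surface embedded in $S^n\subset\R^{n+1}$, with $n$ arbitrary. If the map $x\mapsto-x$ preserves $\Sigma$ and its orientation, then $W(\Sigma)\ge6\pi$.\hfill$\Box$
\end{Th}

\medskip

Theorem~\ref{th-1} comes from the following observations. To a point $y\in\Sigma$ and a radius $r$ we attach a {\it defect} $D(y,r)\in[\delta,4\pi]$, where $\delta=8\pi-W(\Sigma)$. It is close to $4\pi$ where $\Sigma$ looks like one plane and close to $0$ where it looks like two, and it increases as $r$ decreases.

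The first observation is that, where $\Sigma$ is nearly conical and nearly invariant in one direction, $D$ is close to a multiple of $4\pi$, with an error which is {\it quadratic} in the lack of symmetry. The reason is that a closed curve crosses a sphere an even number of times. This error is of the same order as the increment of $D$ between two consecutive scales, so that $D$ has to grow geometrically.

The second observation is that, on a domain of $\Sigma$, the integral of $|\bB^0|^2$ agrees modulo $4\pi$ with a quantity controlled by $W$ alone, up to a boundary term. This replaces Allard's regularity theorem and is insensitive to the codimension.

\medskip

\noindent{\it Final Remarks :}
\begin{itemize}
\item[i)] We do not determine the best exponent. Lawson's surfaces show that $q\ge1$, and we do not know whether $q=1$ is admissible in arbitrary codimension. The constants can be computed from the proof, but they are far too large to settle Kusner's conjecture for the finitely many types left aside by theorem~\ref{th-2}.

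\item[ii)] No Euler--Lagrange equation is used. For Willmore surfaces, theorem~\ref{th-1} shows that the topological hypothesis in the compactness theorem of \cite{Ri1} always holds, with a bound depending only on $\delta$. For a minimal surface of $S^n$, $W$ is the area, and (\ref{I.3}) holds uniformly in $n$.

\item[iii)] Several ingredients are classical. Identity (\ref{II.2}) is Simon's monotonicity formula \cite{Si1}. The vector field in the first step of lemma~\ref{lm-III.1} is of the type used in \cite{Si2}, and lemma~\ref{lm-A.1} is a form of Allard's constancy lemma \cite{All}. Producing a direction of invariance from two centres is Federer's dimension reduction, made quantitative in \cite{CN}. In a fixed $\R^m$, regularity statements related to lemma~\ref{lm-IV.3} are proved by other methods in \cite{KLS} and \cite{BZ}. The proof of theorem~\ref{th-4} uses an integral formula in the manner of Pohl \cite{Po}.
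\end{itemize}

\medskip

Section 2 introduces the defect. Sections 3 and 4 establish the two congruences. Theorem~\ref{th-1} is proved in section 5, theorems~\ref{th-2} and \ref{th-3} in section 6, and theorem~\ref{th-4} in section 7. The appendix contains the constancy lemma.

\section{The defect}

In sections 2 to 5, $\Sigma\subset\R^m$ is a closed connected surface with
\[
W(\Sigma)=8\pi-\delta\quad,\qquad 0<\delta\le4\pi\quad.
\]
It is embedded by \cite{LY}. The letters $C$ and $c$ denote positive {\it absolute} constants, and $O(X)$ is a quantity bounded by $CX$.

For $y\in\Sigma$, the {\it ball} $\Sigma_r(y)$ is the set $\{x\in\Sigma:|x-y|<r\}$. The tangent and normal components at $x$ of a vector $v$ are written $v^\top$ and $v^\perp$. We shall use the measures
\[
\mu=|\bB^0|^2da\ ,\qquad\nu=|\bH|^2da\ ,\qquad
\sigma_y=\Big|\bH+2\,\frac{(x-y)^\perp}{|x-y|^2}\Big|^2da\ ,\qquad\tau_y=\sigma_y+\nu\ ,
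\]
and the function $\beta_y(x)=|(x-y)^\perp|/|x-y|$. From the definitions,
\be
\label{II.1}
\beta_y^2\ da\le\frac12\,|x-y|^2\ d\tau_y\quad.
\ee
Since $\Delta x=2\bH$, we have away from $y$
\[
\Delta\log|x-y|^2=4\,\frac{|(x-y)^\perp|^2}{|x-y|^4}+4\,\frac{\bH\cdot(x-y)}{|x-y|^2}\quad.
\]
Taking the pole into account and then integrating over $\Sigma$, we obtain
\be
\label{II.2}
\Delta\log|x-y|^2=4\pi\,\mathrm{Dirac}_y+\sigma_y-\nu\quad,\qquad\sigma_y(\Sigma)=W(\Sigma)-4\pi\quad.
\ee
These two identities hold on any closed embedded surface. In our situation they give $\sigma_y(\Sigma)=4\pi-\delta$ and $\tau_y(\Sigma)\le12\pi$.

Fix a smooth function $\chi$ on $[0,\infty)$ with $\chi(0)=1$, $\chi'<0$ on $[0,1)$ and $\chi=0$ on $[1,\infty)$.

\begin{Dfi}
{\bf[Defect.]} For $y\in\Sigma$ and $r>0$ we set
\[
D(y,r)=4\pi-\int_\Sigma\chi\Big(\frac{|x-y|^2}{r^2}\Big)\,d\sigma_y\quad.
\]
\hfill$\Box$
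\end{Dfi}

The function $r\mapsto D(y,r)$ is continuous and non increasing, and
\be
\label{II.3}
\delta\le D(y,r)\le4\pi\quad.
\ee
As $\Sigma$ is smooth, compact and embedded, the density of $\sigma_y$ is bounded independently of $y$. Hence $D(y,r)\to4\pi$ as $r\to0$, uniformly in $y$. Testing (\ref{II.2}) against the cut-off function gives
\be
\label{II.4}
8\pi-D(y,r)=\int_\Sigma\chi\,d\nu+\frac4{r^2}\int_\Sigma|\chi'|\,(1-\beta_y^2)\,da\quad,
\ee
where $\chi$ and $\chi'$ are evaluated at $|x-y|^2/r^2$.

\begin{Lma}
\label{lm-II.1}
Let $0<s\le1$. Every set $E\subset\Sigma$ of diameter at most $r$ can be covered by at most $Cs^{-2}$ balls of radius $sr$ centred in $E$, in such a way that each point of $\Sigma$ belongs to at most $C$ of the concentric balls of radius $2sr$.\hfill$\Box$
\end{Lma}

\noindent{\bf Proof of lemma~\ref{lm-II.1}.}
By (\ref{II.1}), (\ref{II.3}) and (\ref{II.4}) we have $r^{-2}\int|\chi'|\,da\le C$. Since $|\chi'|\ge c$ on $[0,1/4]$, it follows that $Area(\Sigma_r(y))\le Cr^2$ for all $y$ and $r$. The same formulas give
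\[
4\pi\le\nu(\Sigma_r(y))+C\,r^{-2}\,Area(\Sigma_r(y))\quad.
\]
Consider $k$ points of a ball of radius $2r$ at mutual distance at least $sr$. The balls of radius $sr/2$ around them are disjoint. Adding the last inequality over these balls, we get $4\pi k\le8\pi+Cs^{-2}$. A maximal $sr$-separated subset of $E$ therefore provides the covering. The bound on the overlap is the same count, applied in a ball of radius $2sr$.\hfill$\Box$

\section{The defect modulo $4\pi$}

\begin{Lma}
\label{lm-III.1}
Let $y\in\Sigma$, $r>0$, let $e$ be a unit vector of $\R^m$, and set
\[
{\mathcal E}=\frac1{r^2}\int_{\Sigma_{4r}(y)}\big(|e^\perp|^2+\beta_y^2\big)\,da+\nu(\Sigma_{4r}(y))\quad.
\]
Then $\dist(D(y,r),4\pi\Z)\le C\,{\mathcal E}$.\hfill$\Box$
\end{Lma}

\noindent{\bf Proof of lemma~\ref{lm-III.1}.}
We may assume $y=0$ and $r=1$. Write $h=x\cdot e$, $x'=x-he$ and $\rho=|x'|$. On $\Sigma_4(0)$ we have $|x'^\perp|\le4\beta_0+4|e^\perp|$, so that
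\be
\label{III.1}
\int_{\Sigma_4(0)}\big(|x'^\perp|^2+|e^\perp|^2+|\bH|^2\big)\,da\le C\,{\mathcal E}\quad.
\ee
We shall apply the first variation formula $\int\dv_\Sigma X\,da=-2\int\bH\cdot X\,da$ to three vector fields supported in $\{|x|<4\}$.

\medskip

{\it Step 1 : moving away from the axis.} Let $f(\rho,h)=|\chi'|(\rho^2+h^2)$. Fix $\psi\in C_c^\infty((1,2))$ of integral $1$ and define
\[
f_1(\rho,h)=\psi(\rho)\int_0^\infty f(s,h)\,ds\quad,\qquad g(\rho,h)=\frac1\rho\int_0^\rho(f-f_1)(s,h)\,ds\quad.
\]
The function $g$ vanishes unless $\rho\le2$ and $|h|\le1$. It is a smooth function of $(\rho^2,h)$, so $g$, $\p_hg$ and $\rho^{-1}\p_\rho g$ are bounded. We have $\dv_\Sigma x'=1+|e^\perp|^2$ and $e^\top\cdot x'^\top=-e^\perp\cdot x'^\perp$. For $X=g\,x'$ this gives
\[
\dv_\Sigma X=\p_\rho(\rho g)+g\,|e^\perp|^2-\frac{\p_\rho g}{\rho}\,|x'^\perp|^2-\p_hg\ e^\perp\cdot x'^\perp\quad,
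\]
while $\bH\cdot X=g\,\bH\cdot x'^\perp$. As $\p_\rho(\rho g)=f-f_1$, we deduce from (\ref{III.1}) that $\int(f-f_1)\,da=O({\mathcal E})$. With (\ref{II.4}) this yields
\be
\label{III.2}
8\pi-D(0,1)=4\int_\Sigma f_1\,da+O({\mathcal E})\quad.
\ee
Note also that $\int f_1\,d\rho\,dh=\int_{\rho>0}f\,d\rho\,dh=\pi/2$.

\medskip

{\it Step 2 : counting the sheets.} Let $Q=(1/2,5/2)\times(-2,2)$. This rectangle contains the support of $f_1$. Let $\Pi=(\rho,h)$, restricted to $\Sigma$, and for a point of $Q$ let $N$ be the number of its preimages under $\Pi$.

For almost every $h_0$, the set $\Sigma\cap\{h=h_0\}$ is a finite union of closed curves. For almost every $\rho_0$ these curves cross $\{\rho=\rho_0\}$ transversally. Hence
\be
\label{III.3}
N\mbox{ is an even integer almost everywhere in }Q\quad.
\ee

On $\Pi^{-1}(Q)$ set $u=x'/\rho$ and $S=|u^\perp|^2+|e^\perp|^2$. By (\ref{III.1}), the integral of $S$ over $\Pi^{-1}(Q)$ is $O({\mathcal E})$. The gradients of $\rho$ and $h$ on $\Sigma$ are $u^\top$ and $e^\top$. Their Gram matrix is the identity minus the Gram matrix of $(u^\perp,e^\perp)$. The Jacobian $J$ of $\Pi$ therefore satisfies $1-S\le J^2\le J\le1$, and the area formula gives
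\be
\label{III.4}
\Big|\int_\Sigma\zeta\circ\Pi\ da-\int_Q\zeta\,N\Big|\le C\,{\mathcal E}\,\|\zeta\|_\infty\qquad\mbox{for }\zeta\in C_c^\infty(Q)\quad.
\ee
We have $\dv_\Sigma u=(2-|e^\top|^2-|u^\top|^2)/\rho=S/\rho$. Consequently
\[
\dv_\Sigma(\zeta u)=\p_\rho\zeta+O(S\,\|\zeta\|_{C^1})\quad,\qquad\dv_\Sigma(\zeta e)=\p_h\zeta+O(S\,\|\zeta\|_{C^1})\quad.
\]
Moreover $|\bH\cdot u|$ and $|\bH\cdot e|$ are at most $|\bH|^2+S$. The first variation formula and (\ref{III.4}) then imply
\be
\label{III.5}
\Big|\int_QN\,\nabla\zeta\Big|\le C\,{\mathcal E}\,\|\zeta\|_{C^1}\qquad\mbox{for }\zeta\in C_c^\infty(Q)\quad.
\ee

\medskip

{\it Step 3 : conclusion.} Let $\vartheta=2f_1/\pi$, a fixed test function of integral $1$. By (\ref{III.2}) and (\ref{III.4}),
\[
8\pi-D(0,1)=2\pi\int_QN\,\vartheta+O({\mathcal E})\quad.
\]
By (\ref{III.3}), (\ref{III.5}) and lemma~\ref{lm-A.1}, the number $\int_QN\vartheta$ is within $C{\mathcal E}$ of an even integer.\hfill$\Box$

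\medskip

We now take for $e$ the direction of a second point of $\Sigma$.

\begin{Lma}
\label{lm-III.2}
There is an absolute constant $C_1\ge1$ such that, for $y,y_0\in\Sigma$ with $\ell=|y-y_0|\ge8r$,
\be
\label{III.6}
\dist(D(y,r),4\pi\Z)\le C_1\Big[D(y,r)-D(y,8r)+\frac{\ell^2}{r^2}\,\tau_{y_0}(\Sigma_{4r}(y))\Big]\quad.
\ee
\hfill$\Box$
\end{Lma}

\noindent{\bf Proof of lemma~\ref{lm-III.2}.}
Take $e=(y-y_0)/\ell$. Writing $\ell e=(x-y_0)-(x-y)$, we see that $|e^\perp|\le\frac32\beta_{y_0}+\frac12\beta_y$ on $\Sigma_{4r}(y)$. By (\ref{II.1}),
\[
\frac1{r^2}\int_{\Sigma_{4r}(y)}\beta_{y_0}^2\,da\le C\,\frac{\ell^2}{r^2}\,\tau_{y_0}(\Sigma_{4r}(y))\quad.
\]
The function $\chi(t/64)-\chi(t)$ is non negative, and it is at least $ct$ for $0\le t\le16$. Using (\ref{II.1}) again,
\[
\frac1{r^2}\int_{\Sigma_{4r}(y)}\beta_y^2\,da\le C\,\big[D(y,r)-D(y,8r)\big]+8\,\nu(\Sigma_{4r}(y))\quad.
\]
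Since $\nu\le\tau_{y_0}$, the result follows from lemma~\ref{lm-III.1}.\hfill$\Box$

\section{The curvature modulo $4\pi$}

\begin{Lma}
\label{lm-IV.1}
Let $\Omega\subset\Sigma$ be an open set with smooth boundary and let $y\in\Sigma\setminus\p\Omega$. Then
\be
\label{IV.1}
\dist\big(\mu(\Omega)-\tau_y(\Omega),\,4\pi\Z\big)\le C\int_{\p\Omega}\Big(\beta_y\,|\bB|+\frac{\beta_y^2}{|x-y|}\Big)\,ds\quad.
\ee
\hfill$\Box$
\end{Lma}

\noindent{\bf Proof of lemma~\ref{lm-IV.1}.}
We take $y=0$ and write $\beta=\beta_0$. Let $n$ be the outer conormal of $\p\Omega$, let $T$ be a unit tangent, and let $k_g=\nabla_Tn\cdot T$ be the geodesic curvature. Recall that $\mu=2\nu-2K\,da$. The Gauss--Bonnet theorem, which does not require orientability, and (\ref{II.2}) give
\[
\mu(\Omega)\equiv2\nu(\Omega)+2\int_{\p\Omega}k_g\quad,\qquad\sigma_0(\Omega)-\nu(\Omega)\equiv2\int_{\p\Omega}\p_n\log|x|\quad,
\]
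both modulo $4\pi$. It is thus enough to prove, for each component $\Gamma$ of $\p\Omega$, that
\be
\label{IV.2}
\dist\Big(\int_\Gamma(k_g-\p_n\log|x|),\,2\pi\Z\Big)\le C\,I\quad,\qquad I=\int_\Gamma\Big(\beta|\bB|+\frac{\beta^2}{|x|}\Big)\quad.
\ee
We may assume $I\le1/16$, since otherwise (\ref{IV.2}) is trivial.

Orient $T\Sigma$ along $\Gamma$ by the frame $(n,T)$. Any other positive orthonormal frame $(E_1,E_2)$ along $\Gamma$ differs from it by a rotation, so
\be
\label{IV.3}
\int_\Gamma k_g\equiv\int_\Gamma\nabla_TE_1\cdot E_2\quad\mbox{ modulo }2\pi\quad.
\ee
Differentiating $x^\perp/|x|$ gives $|\p_T\beta^2|\le2(\beta|\bB|+\beta^2/|x|)$. The oscillation of $\beta^2$ on $\Gamma$ is therefore at most $1/8$. Hence either $\beta^2\le1/2$ everywhere on $\Gamma$, or $\beta^2\ge1/4$ everywhere on $\Gamma$.

In the first case we choose $E_1=x^\top/|x^\top|$. Since $T\cdot E_2=n\cdot E_1$,
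\[
\nabla_TE_1\cdot E_2=\frac{n\cdot E_1+\bB(T,E_2)\cdot x^\perp}{|x^\top|}\quad,\qquad\p_n\log|x|=\frac{|x^\top|}{|x|^2}\ n\cdot E_1\quad.
\]
The difference of these two quantities is
\[
\frac{\beta^2\ n\cdot E_1+\bB(T,E_2)\cdot x^\perp}{|x^\top|}\quad.
\]
As $|x^\top|\ge|x|/\sqrt2$, (\ref{IV.2}) follows from (\ref{IV.3}).

In the second case $\int_\Gamma|\bB|\le2I\le1/8$ and $\int_\Gamma|\p_n\log|x||\le4I$. Let $v$ be a constant unit vector which is tangent to $\Sigma$ at one point of $\Gamma$. Then $|v^\perp|\le\int_\Gamma|\bB|\le1/8$ all along $\Gamma$. For $E_1=v^\top/|v^\top|$ we have
\[
|\nabla_TE_1\cdot E_2|=\frac{|\bB(T,E_2)\cdot v^\perp|}{|v^\top|}\le|\bB|\quad,
\]
and (\ref{IV.2}) follows again from (\ref{IV.3}).\hfill$\Box$

\medskip

When $\mu$ is small, the congruence becomes an inequality.

\begin{Lma}
\label{lm-IV.2}
Let $y,z\in\Sigma$, $r>0$ and $\ell=r+|y-z|$. If $\mu(\Sigma_{2r}(z))\le1$, then for all $0<\theta\le1$
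\be
\label{IV.4}
\mu(\Sigma_r(z))\le\theta\,\mu(\Sigma_{2r}(z))+\frac{C\,\ell^2}{\theta\,r^2}\ \tau_y(\Sigma_{2r}(z))\quad.
\ee
\hfill$\Box$
\end{Lma}

\noindent{\bf Proof of lemma~\ref{lm-IV.2}.}
For almost every $t\in(r,2r)$, lemma~\ref{lm-IV.1} applies to $\Omega=\Sigma_t(z)$. If $\mu(\Omega)-\tau_y(\Omega)$ is positive, it lies in $(0,1]$ and is equal to its distance to $4\pi\Z$. In all cases, $\mu(\Omega)-\tau_y(\Omega)$ is therefore bounded by the right-hand side of (\ref{IV.1}). Averaging in $t$ with the coarea formula gives
\[
\mu(\Sigma_r(z))\le\tau_y(\Sigma_{2r}(z))+\frac Cr\int_{\Sigma_{2r}(z)}\Big(\beta_y|\bB|+\frac{\beta_y^2}{|x-y|}\Big)\,da\quad.
\]
On $\Sigma_{2r}(z)$ we have $|x-y|\le2\ell$, and $|\bB|^2da=\mu+2\nu\le\mu+2\tau_y$. We conclude by (\ref{II.1}) and Young's inequality.\hfill$\Box$

\begin{Lma}
\label{lm-IV.3}
There is an absolute constant $\ep_0\in(0,1]$ with the following property. If $\nu(\Sigma_r(y))\le\ep_0$ and $D(z,r)\ge4\pi-\ep_0$ for all $z\in\Sigma_r(y)$, then $\mu(\Sigma_{r/8}(y))\le1$.\hfill$\Box$
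\end{Lma}

\noindent{\bf Proof of lemma~\ref{lm-IV.3}.}
For $t\le r/16$, let $P(t)$ be the statement that $\mu(\Sigma_{2t}(z))\le1$ for all $z\in\Sigma_{r-8t}(y)$. It is true for small $t$ because $\Sigma$ is smooth. We show that $P(t)$ implies $P(2t)$ when $t\le r/32$. This gives $P(r/16)$, and hence the lemma.

Let $z\in\Sigma_{r-16t}(y)$. By lemma~\ref{lm-II.1}, $\Sigma_{4t}(z)$ is covered by $C$ balls $\Sigma_t(z')$ with $z'\in\Sigma_{4t}(z)\subset\Sigma_{r-8t}(y)$. The hypothesis on $D(z',r)$ gives $\sigma_{z'}(\Sigma_{r/2}(z'))\le\ep_0/\chi(1/4)$. Therefore $\tau_{z'}(\Sigma_{2t}(z'))\le C\ep_0$.

By $P(t)$ we may apply lemma~\ref{lm-IV.2} with both points equal to $z'$ and with $\theta=\sqrt{\ep_0}$. We get $\mu(\Sigma_t(z'))\le C\sqrt{\ep_0}$. Thus $\mu(\Sigma_{4t}(z))\le C\sqrt{\ep_0}$, which is at most $1$ if $\ep_0$ is small enough.\hfill$\Box$

\section{The curvature bound below $8\pi$}

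In this section we prove theorem~\ref{th-1}. We fix $\ep_0$ as in lemma~\ref{lm-IV.3} and $C_1$ as in lemma~\ref{lm-III.2}, and we define $d_*$, $c_0$, $c_1$ and $\al>0$ by
\[
d_*=4\pi-\ep_0\ ,\qquad c_0=\frac{\ep_0}{4\pi}\ ,\qquad c_1=\frac{c_0}{2^{13}C_1}\ ,\qquad8^\al=1+\frac{c_0}{2C_1}\ .
\]
Observe that
\be
\label{V.1}
\dist(D,4\pi\Z)\ge c_0\,D\qquad\mbox{ for }0\le D\le d_*\quad.
\ee
Two parameters $\eta\in(0,c_0]$ and $p\ge6/\al$ will be chosen in the proof of lemma~\ref{lm-V.2}. Until then, the constants $C$ do not depend on them.

\begin{Dfi}
{\bf[Admissible balls.]} Let $0<d\le d_*$. The ball $\Sigma_r(y)$ is $d$-admissible if
\[
\nu(\Sigma_{64r}(y))\le\eta\,d\qquad\mbox{ and }\qquad D(z,64r)\ge d\quad\mbox{ for all }z\in\Sigma_{64r}(y)\quad.
\]
We denote by $F(d)$ the supremum of $\mu(\Sigma_r(y))$ over all $d$-admissible balls, and we set
\[
M=\sup_{0<d\le d_*}d^{\,p}\,F(d)\quad.
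\]
\hfill$\Box$
\end{Dfi}

The number $M$ is finite because $F\le\mu(\Sigma)$. Lemma~\ref{lm-IV.3} gives $F(d_*)\le1$. Our aim is to bound $M$ by an absolute constant.

We first estimate $\mu$ on an annulus in which $\Sigma$ is nearly conical. The estimate has to be summable over arbitrarily many annuli.

\begin{Lma}
\label{lm-V.1}
Let $y_0\in\Sigma$, $R>0$, $0<d\le d_*$, and set
\[
A=\{x\in\Sigma:R\le|x-y_0|<2R\}\ ,\qquad A^*=\{x\in\Sigma:R/4\le|x-y_0|<8R\}\ .
\]
Assume that $D(z,R)\ge d$ for all $z\in A^*$, that $\nu(A^*)\le\eta d$, and that $a:=\tau_{y_0}(A^*)\le c_1d$. Then for all $0<\theta\le1$
\be
\label{V.2}
\mu(A)\le C\,M\,d^{-p}\,\Big(\frac ad\Big)^2+\theta\,\mu(A^*)+\frac C\theta\ d^{-2/\al}\,a\quad.
\ee
\hfill$\Box$
\end{Lma}

\noindent{\bf Proof of lemma~\ref{lm-V.1}.}
Let $A'=\{x\in\Sigma:R/2\le|x-y_0|<4R\}$ and $r_j=8^{-j}R/16$. We claim that, for every integer $j\ge0$ such that $a\le c_18^{-2j}d$,
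\be
\label{V.3}
D(z,r_j)\ge\min\{d_*,\,8^{j\al}d\}\qquad\mbox{ for all }z\in A'\quad.
\ee
For $j=0$ this follows from the hypothesis. Let $j\ge1$, and assume (\ref{V.3}) for $j-1$. Let $z\in A'$ be such that $D(z,r_j)\le d_*$, the other case being trivial. With $\ell=|z-y_0|$ we have $8r_j\le\ell\le4R$ and $\Sigma_{4r_j}(z)\subset A^*$. Hence
\[
C_1\,\frac{\ell^2}{r_j^2}\,\tau_{y_0}(\Sigma_{4r_j}(z))\le C_1\,2^{12}\,8^{2j}\,a\le\frac{c_0}2\,d\le\frac{c_0}2\,D(z,r_j)\quad.
\]
Lemma~\ref{lm-III.2} and (\ref{V.1}) now give
\[
\frac{c_0}2\,D(z,r_j)\le C_1\,\big[D(z,r_j)-D(z,r_{j-1})\big]\quad.
\]
So $D(z,r_j)\ge8^\al D(z,r_{j-1})$, and the claim follows.

Let $j_*\ge0$ be the least integer with $8^{j_*\al}d\ge d_*$. It satisfies $8^{j_*}\le C\,d^{-1/\al}$. We distinguish two cases.

\medskip

{\it Case 1 : $a>c_18^{-2j_*}d$.} Let $j$ be the largest integer with $a\le c_18^{-2j}d$. Then $0\le j<j_*$ and $8^{-2j}\le C\,a/d$. For $z\in A$ we have $\Sigma_{r_j}(z)\subset A'$. By (\ref{V.3}), the ball $\Sigma_{r_j/64}(z)$ is therefore $8^{j\al}d$-admissible. By lemma~\ref{lm-II.1}, $A$ is covered by $C\,8^{2j}$ such balls. Since $\al p\ge6$,
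\[
\mu(A)\le C\,8^{2j}\,M\,(8^{j\al}d)^{-p}\le C\,M\,d^{-p}\,8^{-4j}\le C\,M\,d^{-p}\,(a/d)^2\quad.
\]

{\it Case 2 : $a\le c_18^{-2j_*}d$.} By (\ref{V.3}) we have $D(\cdot,r_{j_*})\ge d_*$ on $A'$. Also $\nu(A')\le\eta d\le\ep_0$. Set $t=r_{j_*}/16$. Lemma~\ref{lm-IV.3} shows that $\mu(\Sigma_{2t}(z))\le1$ for all $z\in A$.

Cover $A$ by balls $\Sigma_t(z)$ as in lemma~\ref{lm-II.1}, and apply lemma~\ref{lm-IV.2} to each of them with $y=y_0$. Here $\ell/t\le C\,8^{j_*}\le C\,d^{-1/\al}$. The doubled balls lie in $A^*$ and have bounded overlap. We obtain, for all $0<\theta'\le1$,
\[
\mu(A)\le C\,\theta'\,\mu(A^*)+\frac C{\theta'}\ d^{-2/\al}\,a\quad.
\]
Taking $\theta'=\theta/C$ completes the proof.\hfill$\Box$

\begin{Lma}
\label{lm-V.2}
There are absolute choices of $\eta$ and $p$ for which $M\le C$.\hfill$\Box$
\end{Lma}

\noindent{\bf Proof of lemma~\ref{lm-V.2}.}
Let $d<d_*$, let $\Sigma_r(y)$ be $d$-admissible, and set $d'=\min\{(1+\eta)d,\,d_*\}$. Since $F(d_*)\le1$,
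\be
\label{V.4}
F(d')\le1+M\,(1+\eta)^{-p}\,d^{-p}\quad.
\ee
Let $t$ be the largest number in $(0,r]$ such that
\[
D(z,t)\ge d'\qquad\mbox{ for all }z\in\Sigma_{2r}(y)\quad.
\]
It exists because $D(z,\cdot)$ is continuous and tends to $4\pi$ at $0$, uniformly in $z$. Every ball $\Sigma_{t/64}(z)$ with $z\in\Sigma_r(y)$ is $d'$-admissible. By lemma~\ref{lm-II.1} we then have
\be
\label{V.5}
\mu(E)\le C\,F(d')\qquad\mbox{ for every }E\subset\Sigma_r(y)\mbox{ of diameter at most }16\,t\quad.
\ee
If $t\ge r/4$, this applies to $E=\Sigma_r(y)$, and (\ref{V.7}) below holds.

Assume now $t<r/4$. By the maximality of $t$, there is $y_0\in\Sigma_{2r}(y)$ with $D(y_0,2t)<d'$. On the other hand $D(y_0,64r)\ge d$. Hence
\[
\int_\Sigma\Big[\chi\Big(\frac{|x-y_0|^2}{(64r)^2}\Big)-\chi\Big(\frac{|x-y_0|^2}{(2t)^2}\Big)\Big]\,d\sigma_{y_0}\le\eta\,d\quad.
\]
The integrand is non negative, and it is at least $\chi(1/4)$ on the set
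\[
Z=\{x\in\Sigma:2t\le|x-y_0|<32r\}\subset\Sigma_{64r}(y)\quad.
\]
Since also $\nu(Z)\le\eta d$, we have
\be
\label{V.6}
\tau_{y_0}(Z)\le C\,\eta\,d\quad.
\ee

Consider the radii $R_k=2^{k+3}t$, $k\ge0$, which are less than $3r$. Let $A_k$, $A_k^*$ and $a_k$ be the corresponding objects of lemma~\ref{lm-V.1}. The $A_k$ cover $\Sigma_r(y)\setminus\Sigma_{8t}(y_0)$. The $A_k^*$ lie in $Z\cap\Sigma_{26r}(y)$, and each point belongs to at most $5$ of them.

By (\ref{V.6}), $\sum_ka_k\le C\eta d$. If $\eta$ is small enough, lemma~\ref{lm-V.1} therefore applies to each $A_k$, and $\sum_k(a_k/d)^2\le C\eta^2$. Moreover $\Sigma_{26r}(y)$ is covered by $C$ balls of radius $r/2$ centred in it, and these are $d$-admissible. So $\sum_k\mu(A_k^*)\le C\,F(d)$.

We add the inequalities (\ref{V.2}), and we apply (\ref{V.5}) to $\Sigma_r(y)\cap\Sigma_{8t}(y_0)$. This gives
\be
\label{V.7}
\mu(\Sigma_r(y))\le C\,F(d')+C\,\eta^2M\,d^{-p}+C\,\theta\,F(d)+\frac C\theta\,d^{-2/\al}\quad.
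\ee
Multiply by $d^{\,p}$, use (\ref{V.4}), and take the supremum over the admissible balls and over $d$. Recalling that $F(d_*)\le1$, we find
\[
M\le C_2\,\big[(1+\eta)^{-p}+\eta^2+\theta\big]\,M+C_2\,\theta^{-1}(4\pi)^p\quad,
\]
where $C_2$ does not depend on $\eta$, $\theta$ or $p$. We first choose $\eta$ and $\theta$ small, and then $p$ large, so that the coefficient of $M$ on the right is at most $1/2$. As $M$ is finite, the lemma follows.\hfill$\Box$

\medskip

From now on $\eta$ and $p$ are fixed. It remains to deal with the places where $\nu$ is not small. We use the decomposition theorem of Grigor'yan, Netrusov and Yau (\cite{GNY}, theorem 1.1), which reads as follows.

\medskip

{\it Let $X$ be a metric space with precompact balls, in which every ball can be covered by $N_0$ balls of half its radius. Let $\mu$ be a finite non-atomic Radon measure on $X$. For every integer $k\ge1$ there are $k$ annuli $E_i=\{s_i\le\dist(\cdot,y_i)<S_i\}$, with $s_i\ge0$, such that $\mu(E_i)\ge c\,\mu(X)/k$ and such that the annuli $2E_i=\{s_i/2\le\dist(\cdot,y_i)<2S_i\}$ are disjoint. The constant $c>0$ depends only on $N_0$.}

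\medskip

\noindent{\bf Proof of theorem~\ref{th-1}.}
Let $d=\min\{\delta,d_*\}$. Then $d\ge\delta/2$, and $D\ge d$ at all points and all radii by (\ref{II.3}).

We apply the decomposition theorem to $\Sigma$, with the Euclidean distance and the measure $\mu$, taking for $k$ the least integer above $8\pi/(\eta d)$. By lemma~\ref{lm-II.1}, $N_0$ is an absolute constant. Since $\nu(\Sigma)<8\pi$, one of the annuli, which we call $E$, satisfies
\be
\label{V.8}
\mu(E)\ge c\,d\,\mu(\Sigma)\qquad\mbox{ and }\qquad\nu(2E)\le\eta\,d\quad.
\ee
Let $y_0$ be its centre. For $j\in\Z$, let $A_j$, $A_j^*$ and $a_j$ be the objects of lemma~\ref{lm-V.1} for $R=2^j$. We have $\sum_ja_j\le5\,\tau_{y_0}(\Sigma)\le C$.

At most $C/d$ indices satisfy $a_j>\min\{c_1,\eta\}\,d$. For such an index, cover $E\cap A_j$ by $C$ balls of radius $2^j/128$ centred in $E\cap A_j$. The concentric balls of radius $2^j/2$ lie in $2E$. By (\ref{V.8}), the balls of the covering are thus $d$-admissible. Lemma~\ref{lm-V.2} gives $\mu(E\cap A_j)\le C\,d^{-p}$.

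For all other indices lemma~\ref{lm-V.1} applies, because $\nu\le\tau_{y_0}$. For these indices we also have $(a_j/d)^2\le a_j/d$.

Adding all the contributions we obtain
\[
c\,d\,\mu(\Sigma)\le\mu(E)\le C\,d^{-p-1}+5\,\theta\,\mu(\Sigma)+\frac C\theta\,d^{-2/\al}\quad.
\]
We take for $\theta$ a small absolute multiple of $d$ and absorb the second term. Since $2/\al\le p$, this gives
\[
\mu(\Sigma)\le C\,\delta^{-p-2}\quad.
\]
As $\int|\bB|^2da=\mu(\Sigma)+2W(\Sigma)$, we have proved (\ref{I.2}) with $q=p+2$. By (\ref{I.1}) we have $4\pi\,b(\Sigma)\le\mu(\Sigma)$, which gives (\ref{I.3}) when $W(\Sigma)<8\pi$. When $W(\Sigma)\ge8\pi$, (\ref{I.3}) is obvious.\hfill$\Box$

\section{Lower bounds and conformal classes}

\noindent{\bf Proof of theorem~\ref{th-2}.}
Part i) follows from (\ref{I.3}), because $2\pi^2<8\pi$.

For ii), set $\ep_1=\ep_0/2$ and assume $W(\Sigma)<4\pi+\ep_1$. Fix two distinct points $y,z\in\Sigma$, and let $\iota_w$ denote the inversion in the unit sphere centred at $w$. The surface $\iota_z(\Sigma\setminus\{z\})$ has $|\bH|^2da=\sigma_z$, by the transformation law of the mean curvature. Its Willmore energy is therefore less than $\ep_1$.

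Choose points $z_j\notin\Sigma$ tending to $z$, and let $\Sigma^j=\iota_{z_j}(\Sigma)$. These closed surfaces have the same energy as $\Sigma$. By (\ref{II.3}), their defect is everywhere at least $4\pi-\ep_0$.

Fix $r>0$. For large $j$, the ball of radius $r$ around $\iota_{z_j}(y)$ in $\Sigma^j$ is contained in the image of a fixed compact subset of $\Sigma\setminus\{z\}$. On this subset $\iota_{z_j}$ converges smoothly to $\iota_z$. The ball thus has Willmore energy at most $\ep_0$ for large $j$. By lemma~\ref{lm-IV.3}, the concentric ball of radius $r/8$ has $\mu$-measure at most $1$.

The measure $\mu$ is invariant under M\"obius transformations. Letting $j\to\infty$ and then $r\to\infty$, we get $\mu(\Sigma)\le1$. By (\ref{I.1}), $b(\Sigma)=0$.\hfill$\Box$

\medskip

\noindent{\bf Proof of theorem~\ref{th-3}.}
Let $g=g_1+\dots+g_k$ with $1\le g_i<g$, so that $k\ge2$. By theorem~\ref{th-2}, each term $W^m_{g_i}-4\pi$ is at least $\ep_1$. If $k\ge4\pi/\ep_1$, the sum of these terms is at least $4\pi$.

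Otherwise, one of the $g_i$ is at least $\ep_1g/4\pi$. By (\ref{I.3}), the corresponding term is at least $4\pi-\ep_1$ as soon as $g$ exceeds an absolute constant. Together with any other term, it again gives a sum of at least $4\pi$.

Hence $\omega_g^m\ge8\pi$. The last assertion follows from the theorem of \cite{KL}, \cite{Ri2} recalled in the introduction.\hfill$\Box$

\section{Antipodal surfaces}

In this section we prove theorem~\ref{th-4}. For $x,y\in\Sigma\subset S^n$, let $t=x\cdot y$, and let $N_x(y)$ be the component of $y$ orthogonal to $x$ and to $T_x\Sigma$. Then
\[
2\,\frac{(x-y)^\perp}{|x-y|^2}=x-\frac{N_x(y)}{1-t}\quad,\qquad2\,\frac{(x+y)^\perp}{|x+y|^2}=x+\frac{N_x(y)}{1+t}\quad.
\]
These two vectors differ by $2N_x(y)/(1-t^2)$. Both $y$ and $-y$ belong to $\Sigma$, so (\ref{II.2}) and the parallelogram law give
\be
\label{VII.1}
W(\Sigma)-4\pi=\frac12\,(\sigma_y+\sigma_{-y})(\Sigma)\ge\int_\Sigma\frac{|N_x(y)|^2}{(1-t^2)^2}\,da(x)\quad.
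\ee

Fix $y$ and define $s(x)=(x-ty)/\sqrt{1-t^2}$ on $\Sigma\setminus\{y,-y\}$. Let $s_1,s_2$ be the components of $s$ along a positive orthonormal basis of $T_y\Sigma$, and set $\lambda=\frac12(s_1\,ds_2-s_2\,ds_1)$.

Along a positively oriented circle shrinking to $y$, the map $s$ converges in $C^1$ to the unit circle of $T_y\Sigma$. The integral of $\lambda$ along it therefore tends to $\pi$. We have $s(-x)=-s(x)$, and the antipodal map preserves the orientation, so the same holds around $-y$. By Stokes' theorem,
\be
\label{VII.2}
\int_\Sigma ds_1\wedge ds_2=-2\pi\quad.
\ee

Let $P$ be the orthogonal projection of $\R^{n+1}$ onto $\{x,y\}^\perp$, and let $\vec T_x$, $\vec T_y$ be the unit tangent $2$-vectors of $\Sigma$ at $x$ and $y$. On $T_x\Sigma$ we have $ds=P/\sqrt{1-t^2}$. Hence
\[
ds_1\wedge ds_2=\frac{\langle P\vec T_x,P\vec T_y\rangle}{1-t^2}\,da\quad.
\]
Inside $x^\perp$, the kernel of $P$ is spanned by the unit vector $(y-tx)/\sqrt{1-t^2}$. It follows that $|P\vec T_x|=|N_x(y)|/\sqrt{1-t^2}$. The same holds with $x$ and $y$ exchanged. From (\ref{VII.2}) we deduce
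\[
2\pi\le\int_\Sigma\frac{|N_x(y)|\,|N_y(x)|}{(1-t^2)^2}\,da(x)\le\frac12\int_\Sigma\frac{|N_x(y)|^2+|N_y(x)|^2}{(1-t^2)^2}\,da(x)\quad.
\]
Integrate this inequality in $y$. The two terms on the right then contribute equally, and (\ref{VII.1}) gives
\[
2\pi\,Area(\Sigma)\le(W(\Sigma)-4\pi)\,Area(\Sigma)\quad.
\]
This proves theorem~\ref{th-4}.\hfill$\Box$

\appendix
\section{Appendix}

\begin{Lma}
\label{lm-A.1}
Let $Q\subset\R^2$ be an open rectangle and let $\vartheta\in C_c^\infty(Q)$ have integral $1$. There is a constant $C$, depending only on $Q$ and $\vartheta$, with the following property. If $N\in L^1(Q)$ and ${\mathcal E}\ge0$ satisfy
\be
\label{A.1}
\Big|\int_QN\,\nabla\zeta\Big|\le{\mathcal E}\,\|\zeta\|_{C^1}\qquad\mbox{ for all }\zeta\in C_c^\infty(Q)\quad,
\ee
then the essential infimum over $Q$ of $|N-\int_QN\vartheta|$ is at most $C\,{\mathcal E}$.\hfill$\Box$
\end{Lma}

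\noindent{\bf Proof of lemma~\ref{lm-A.1}.}
Subtracting a constant from $N$, we may assume $\int N\vartheta=0$. Let $g\in C_c^\infty(Q)$. The function $g-\vartheta\int g$ has zero mean. Integrating in one variable after the other, we can write it as $\p_1\zeta_1+\p_2\zeta_2$, with $\zeta_i\in C_c^\infty(Q)$ and $\|\zeta_i\|_{C^1}\le C\|g\|_{C^1}$. Hence
\be
\label{A.2}
\Big|\int_QN\,g\Big|\le C\,{\mathcal E}\,\|g\|_{C^1}\quad.
\ee

Fix a disc $U$ with closure in $Q$, and a function $\xi\in C_c^\infty(Q)$ equal to $1$ on $U$. For $g\in C_c^\infty(U)$, let $v=\frac1{2\pi}\log|\cdot|\ast g$. Then
\[
g=\dv(\xi\nabla v)-\nabla\xi\cdot\nabla v\quad,
\]
and on $Q$ we have $|\nabla v|\le C\|g\|_\infty\le C\|\nabla^2v\|_{L^\infty(\R^2)}$. Applying (\ref{A.1}) to the first term and (\ref{A.2}) to the second, we get
\[
\Big|\int_QN\,g\Big|\le C\,{\mathcal E}\,\|\nabla^2v\|_{L^\infty(\R^2)}\quad.
\]
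The matrix $\nabla^2v$ is continuous and tends to $0$ at infinity. By the theorems of Hahn--Banach and Riesz, there are measures $E_{ij}$ on $\R^2$, of total variation at most $C{\mathcal E}$, such that
\[
\int_QN\,g=\sum_{i,j}\int_{\R^2}\p_i\p_jv\ dE_{ij}\qquad\mbox{ for all }g\in C_c^\infty(U)\quad.
\]

Let $U'$ be the disc concentric with $U$ of half its radius, and let $\phi_\ep$ be a radial mollifier. For small $\ep$ we have on $U'$
\[
N\ast\phi_\ep=\sum_{i,j}\p_i\p_j\Delta^{-1}(E_{ij}\ast\phi_\ep)\quad.
\]
The operators $\p_i\p_j\Delta^{-1}$ are of weak type $(1,1)$, by the Calder\'on--Zygmund theorem (\cite{St}, chapter II). For every $\lambda>0$, the set $\{x\in U':|N\ast\phi_\ep|>\lambda\}$ therefore has measure at most $C{\mathcal E}/\lambda$. Letting $\ep\to0$, the same bound holds for $N$. If $\lambda>C{\mathcal E}/|U'|$, then $|N|\le\lambda$ on a set of positive measure, which proves the lemma.\hfill$\Box$

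\end{document}
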